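# Countably closed forcing maximizes the $\Sigma_2$ theory of $H(\omega_2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume there is a supercompact cardinal. We prove that every $\Sigma_2$ sentence about $H(\omega_2)$ that can be forced at all is forced by $\mathrm{Col}(\omega_1,\lambda)$ for all sufficiently large $\lambda$. A predicate for a universally Baire set is allowed. With a proper class of supercompact cardinals, this gives $\Sigma^2_2$ generic absoluteness conditioned on a form of Woodin's generic diamond in which $\mathrm{Col}(\omega_1,\mathbb R)$ is replaced by all the collapses $\mathrm{Col}(\omega_1,\lambda)$. No iterability or determinacy hypothesis is used.

## 1. Introduction

In the presence of large cardinals, $\mathsf{MM}^{++}$ gives $H(\omega_2)$ a canonical theory, maximal for $\Pi_2$ sentences [AS, W1]. A basic aim in the study of forcing axioms compatible with CH is to learn how much of the theory of $H(\omega_2)$ can be made canonical when CH or $\diamondsuit$ holds.

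There is no $\Pi_2$-maximal theory containing CH [ALM]. Sakai [S] recently showed that Jensen's Subcomplete Forcing Axiom is consistent with $\diamondsuit^+$, and hence with Kurepa trees. Those two statements are $\Sigma_3$ over $H(\omega_2)$. This paper concerns the level below, the $\Sigma_2$ sentences, which include CH, $\diamondsuit$ and the existence of a Suslin tree. Under CH they are exactly the $\Sigma^2_2$ sentences.

### Previous results

Woodin proved that, given a proper class of measurable Woodin cardinals, all forcing extensions satisfying CH have the same $\Sigma^2_1$ theory [L, W2]. The $\Sigma^2_2$ absoluteness problem asks whether a diamond principle does the same one level up [W2, KW]. Woodin's candidates are $\diamondsuit$ and *generic diamond*:

> $\diamondsuit_G$: $V$ and $V^{\mathrm{Col}(\omega_1,\mathbb R)}$ satisfy the same $\Sigma^2_2$ sentences.

The strongest results I know are the following.

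* Woodin obtained $\Sigma^2_2$ absoluteness conditioned on $\diamondsuit$ from a proper class of supercompact cardinals together with the $\Omega$-provable determinacy of Neeman games [W2, Theorems 3.3 and 3.5]. This determinacy hypothesis is not known to follow from large cardinals.
* Woodin proved that if $\delta$ is a measurable Woodin cardinal, then some forcing extension satisfies every $\Sigma^2_2$ sentence forceable together with CH by a poset in $V_\delta$ [KLZ]. His construction collapses $\omega_1$.
* Farah, Ketchersid, Larson and Magidor used $\diamondsuit$ and large cardinals to build models that are correct about a special kind of $\Sigma_1$ statement, the existence of uncountable homogeneous sets for finite-dimensional partitions [FKLM].

### New results

**Theorem A.** *Let $\delta$ be supercompact and let $U\subseteq\mathbb R$ be universally Baire. There is $\lambda_0<\delta$ such that the following are equivalent for every $\Sigma_2$ sentence $\varphi$.*

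1. *Some partial order forces $(H(\omega_2),\in,U)\models\varphi$.*
2. *$\mathrm{Col}(\omega_1,\lambda)$ forces this for every $\lambda\ge\lambda_0$.*
3. *$\mathrm{Col}(\omega_1,{<}\delta)$ forces this.*

Thus a true $\Pi_2$ sentence about $H(\omega_2)$ that no $\sigma$-closed forcing can destroy cannot be destroyed by any forcing.

Consider the following form of generic diamond.

> $\diamondsuit_G^\infty$: for every $\lambda\ge2^{\aleph_0}$, $V$ and $V^{\mathrm{Col}(\omega_1,\lambda)}$ satisfy the same $\Sigma^2_2$ sentences.

It implies CH. In ZFC it holds in $V^{\mathrm{Col}(\omega_1,\lambda)}$ for all large $\lambda$, because the $\Sigma^2_2$ theory of that model increases with $\lambda$ (Lemma 2.1) and so stabilizes.

**Corollary B.** *Assume there is a proper class of supercompact cardinals. Then all forcing extensions satisfying $\diamondsuit_G^\infty$ have the same $\Sigma^2_2$ theory. It consists of the $\Sigma^2_2$ sentences that can be forced together with CH.*

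The next corollary gives models that are correct about all $\Sigma_1$ statements at once.

**Corollary C.** *Let $\delta$ be supercompact. Suppose a theory $\Theta\in V$ holds in $W_\alpha$, where $W$ is a forcing extension of $V$ and $\alpha>\omega_2^W$ is a limit ordinal. Then in $V^{\mathrm{Col}(\omega_1,<\delta)}$ there is a transitive model $N\supseteq\omega_1$ of $\Theta$, of size $\aleph_1$, with $H(\omega_2)^N\prec_{\Sigma_1}H(\omega_2)$.*

I do not prove that $\diamondsuit$ or $\diamondsuit_G$ alone suffices in Corollary B. For $\diamondsuit_G$, what remains is to lower $\lambda_0$ to $2^{\aleph_0}$. This can be done under König's game reflection principle [K], which we use in the following equivalent form.

**Corollary D.** *Suppose there is a supercompact cardinal and $\omega_2$ is generically supercompact by $\sigma$-closed forcing. Then $\mathrm{Col}(\omega_1,\mathbb R)$ forces every forceable $\Sigma_2$ sentence about $(H(\omega_2),\in)$.*

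The class of sentences is sharp in two respects. Maximality fails if a predicate for the nonstationary ideal is added [LS]. Also, $\diamondsuit_G^\infty$ does not decide the $\Sigma_3$ theory: there is no Kurepa tree in $V^{\mathrm{Col}(\omega_1,<\delta)}$, and a further $\sigma$-closed forcing adds one.

### The method

Suppose $A\subseteq\omega_1$ witnesses $\varphi$ in an extension $W$. A $\sigma$-closed poset in $V$ builds a generic stationary tower image of $A$. If this image is never a witness, we get a monotone function $b$ that assigns to each condition an initial segment of a counterexample.

We would like to evaluate $b$ along a chain in $W$ that reproduces $A$ itself. However, such a chain need not meet the dense sets on which $b$ makes progress. We therefore evaluate $j(b)$, where $j$ is a second stationary tower embedding, constructed along with the chain. The main new step is Lemma 4.2, which says that $j$ can be chosen so that $j(b)$ makes progress along the given chain.

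The use of end-extensions and of two towers comes from Woodin's proof of $\Sigma^2_1$ absoluteness. The capturing argument in §5 is due to Foreman, Magidor and Shelah [FMS] and Woodin.

## 2. Preliminaries

Fix a universally Baire set $U$. In a forcing extension, $U$ denotes its canonical interpretation. Formulas may mention $U$, and $H(\omega_2)$ means $(H(\omega_2),\in,U)$.

If $X$ is an elementary submodel containing a poset $\mathbb P$, an *$X$-generic filter* is a filter on $\mathbb P\cap X$ meeting every dense subset of $\mathbb P$ that belongs to $X$.

### 2.1 Witnesses to $\Sigma_1$ statements

By coding elements of $H(\omega_2)$ as subsets of $\omega_1$, every $\Sigma_2$ sentence can be put in the form
$$\exists A\subseteq\omega_1\ \neg\psi(A),\qquad \psi\text{ a }\Sigma_1\text{ formula}.$$
We always evaluate $\psi(A)$ in $H(\omega_2)$ unless another structure is named.

A *$\psi$-chain* of length $\mathrm{lh}(t)=\alpha\le\omega_1$ is a commuting system of elementary embeddings
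$$t=\langle \pi_{\mu\nu}:(N_\mu,\in,U\cap N_\mu,x_\mu)\to(N_\nu,\in,U\cap N_\nu,x_\nu)\mid\mu\le\nu<\alpha\rangle$$
with the following properties:

* each $N_\nu$ is a countable transitive model of $\mathsf{ZFC}^-$ together with "$\omega_1$ exists", and $x_\nu\in N_\nu$;
* $N_\nu$ satisfies $x_\nu\subseteq\omega_1$ and $\psi(x_\nu)$;
* $\nu\le\omega_1^{N_\nu}$.

The chain *agrees with $A$ below $\gamma$* if $x_\nu\cap\gamma=A\cap\gamma\cap\omega_1^{N_\nu}$ for all $\nu<\alpha$.

**Lemma 2.1.** *Let $A\subseteq\omega_1$.*

(a) *$\psi(A)$ holds if and only if some $\psi$-chain of length $\omega_1$ agrees with $A$ below $\omega_1$.*

(b) (Silver) *$\sigma$-closed forcing preserves $\neg\psi(A)$. Hence it preserves true $\Sigma_2$ sentences about $H(\omega_2)$.*

*Proof.* (a) If $\psi(A)$ holds, collapse an increasing chain of countable $X_\nu\prec H(\omega_2)$ with $\nu\cup\{A\}\subseteq X_\nu$.

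Conversely, the direct limit $(N,x)$ of a chain of length $\omega_1$ is well-founded, so we may take it to be transitive. The map $N_\nu\to N$ fixes the reals and countable ordinals of $N_\nu$. Hence $x=A$, and the predicate of $N$ is $U\cap N$. Since $N\models\psi(A)$, upward absoluteness gives $\psi(A)$.

(b) Suppose a condition forces that $\dot t$ is a chain as in (a). Build below it a descending $\omega_1$-sequence of conditions deciding longer and longer initial segments of $\dot t$. The union of these segments is such a chain in $V$. ∎

### 2.2 Lifting generic filters

**Lemma 2.2.** *Let $\mathbb P,\mathbb S$ be posets and let $p\in\mathbb P$. Suppose $s\in\mathbb S$ forces that $\tau$ is a $V$-generic filter on $\mathbb P$ containing $p$. Then there is $p'\le p$ with this property: whenever $g\ni p'$ is $V$-generic for $\mathbb P$, some forcing extension of $V[g]$ contains a $V$-generic $K\subseteq\mathbb S$ with $s\in K$ and $\tau^K=g$.*

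*Proof.* The name $\tau$ induces a complete homomorphism $\mathrm{RO}(\mathbb P)\to\mathrm{RO}(\mathbb S){\upharpoonright}s$. Its kernel is principal, so it is a complete embedding below some nonzero element $\le p$. Take $p'$ below that element, and force over $V[g]$ with the quotient. ∎

Over a countable model containing these data, $K$ can be found without extending the universe.

### 2.3 The stationary tower

For inaccessible $\rho$, the tower $\mathbb Q_\rho$ consists of the $a\in V_\rho$ that are stationary in $\mathcal P_{\omega_1}(\bigcup a)$. We put $a\le a'$ if $\bigcup a'\subseteq\bigcup a$ and $X\cap\bigcup a'\in a'$ for all $X\in a$.

For countable $X$, let
$$\mathrm{Fil}_\rho(X)=\{a\in\mathbb Q_\rho\cap X: X\cap\textstyle\bigcup a\in a\}.$$
We say that $X$ *captures* $D\subseteq\mathbb Q_\rho$ if $\mathrm{Fil}_\rho(X)$ meets $D$. It is *$\rho$-self-generic* if it captures every dense subset of $\mathbb Q_\rho$ that belongs to $X$.

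Suppose $X$ is elementary in a large rank initial segment and $\rho\in X$. If $a,d\in X$ and $X\cap d\in a\subseteq\mathcal P_{\omega_1}(d)$, then $a$ is stationary in $\mathcal P_{\omega_1}(d)$. It follows that $\mathrm{Fil}_\rho(X)$ is a filter on $\mathbb Q_\rho\cap X$.

We use two theorems of Woodin; see [L, §2.7]. Let $\rho$ be a Woodin cardinal.

**(T1)** If $K\subseteq\mathbb Q_\rho$ is $V$-generic, then the generic ultrapower $j:V\to N$ is well-founded, $N$ is closed under $\omega$-sequences in $V[K]$, and $j(\omega_1)=\rho=\omega_1^{V[K]}$. For $a\in\mathbb Q_\rho$, we have $a\in K$ if and only if $j[\bigcup a]\in j(a)$.

**(T2)** For $a\in\mathbb Q_\rho$, the set of countable $\rho$-self-generic $X\prec V_{\rho+1}$ with $a\in\mathrm{Fil}_\rho(X)$ is stationary. If $\rho'>\rho$ is Woodin, this set is a condition of $\mathbb Q_{\rho'}$ below $a$. It forces that the restriction of the generic filter to $\mathbb Q_\rho$ is $V$-generic.

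## 3. The countably closed poset

Throughout §§3–6, $\delta$ is supercompact, $\psi$ is a $\Sigma_1$ formula, $\mathbb H\in V_\delta$ is a poset, and
$$\Vdash_{\mathbb H}\ \dot A\subseteq\omega_1\ \wedge\ \neg\psi(\dot A).$$
Fix trees $T_0,T_1$ with $p[T_0]=U$ that project to complements in every extension by a poset of size at most $\delta$. Fix $\chi$ above the ranks of these objects, with $\mathrm{cf}(\chi)>|V_{\delta+\omega}|$ and $V_\chi\prec_{\Sigma_n}V$. Here $n$ is large enough for all the statements below.

Write $X\sqsubseteq X'$ if $X\subseteq X'$ and, for every $\alpha\in X\cap\delta$, the two sets have the same elements of rank less than $\alpha$. This relation is transitive, and the union of a $\sqsubseteq$-chain is an upper bound for it.

The following observation is the reason for working with $V_{\delta+\omega}$.

**Lemma 3.1.** *Suppose $\delta\in Z\prec V_\chi$ and $Z\cap V_{\delta+\omega}\subseteq Y\prec V_{\delta+\omega}$. If $f\in Z$ is a function, $y\in Y\cap\mathrm{dom}(f)$ and $f(y)\in V_{\delta+\omega}$, then $f(y)\in Y$. Consequently*
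$$Z(Y)=\{f(y):f\in Z,\ y\in Y\cap\mathrm{dom}(f)\}$$
*is an elementary submodel of $V_\chi$ that includes $Z$, and $Z(Y)\cap V_{\delta+\omega}=Y$.*

*Proof.* Choose $m$ with $y,f(y)\in V_{\delta+m}$. The function $f\cap(V_{\delta+m}\times V_{\delta+m})$ belongs to $Z\cap V_{\delta+\omega}$, hence to $Y$. So $f(y)\in Y$.

Elementarity follows from the Tarski–Vaught test. Indeed, $Y$ is closed under pairing, and every function $V_{\delta+\omega}\to V_\chi$ belongs to $V_\chi$. ∎

For inaccessible $\rho\le\delta$ with $\mathbb H\in V_\rho$, let $\mathbb B_\rho=\mathbb H*\dot{\mathbb Q}_\rho$, formed using the names in $V_\rho$. Put $\mathbb B=\mathbb B_\delta$, so that $\mathbb B_\rho=\mathbb B\cap V_\rho$. Small forcing preserves Woodin cardinals, so (T2) gives:

**(T3)** If $\rho<\delta$ is Woodin and $\mathbb H\in V_\rho$, then every $q\in\mathbb B_\rho$ has an extension in $\mathbb B$ forcing that $\dot G\cap V_\rho$ is $V$-generic for $\mathbb B_\rho$.

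Let $\dot A^*$ be a $\mathbb B$-name for the image of $\dot A$ under the tower embedding of $V^{\mathbb H}$. Put
$$E=\{(q,\alpha)\in\mathbb B\times\delta:q\Vdash\alpha\in\dot A^*\}.$$
For a relation $F$ and a set $g$, write $F[g]=\{x:\exists q\in g\ (q,x)\in F\}$. We will use the following fact several times.

**(D)** Let $F=\{(q,x)\in\mathbb B\times V_\delta:q\Vdash\check x\in\tau\}$ for some name $\tau$. Suppose $\mathbb B,F\in Y\prec V_{\delta+\omega}$, the filter $g$ is $Y$-generic, and $g'\supseteq g$ is a set of pairwise compatible conditions. Then $F[g']\cap Y=F[g]\cap Y$.

This holds because, for $x\in Y$, the dense set of conditions deciding $\check x\in\tau$ is definable from $\mathbb B,F,x$. It therefore meets $g$.

**Definition.** The poset $\mathbb P$ consists of the pairs $p=(Y,g)$ such that $Y\prec V_{\delta+\omega}$ is countable, $\mathbb B,E\in Y$, and $g\subseteq\mathbb B$ is $Y$-generic. The order is
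$$(Y',g')\le(Y,g)\iff Y\sqsubseteq Y'\text{ and }g\subseteq g'.$$
For $p=(Y,g)$, let
$$\gamma_p=\mathrm{otp}(Y\cap\delta),\qquad A_p=\{\mathrm{otp}(Y\cap\alpha):\alpha\in E[g]\cap Y\}.$$

Taking unions in both coordinates shows that $\mathbb P$ is $\sigma$-closed. If $p'\le p$, then $A_{p'}\cap\gamma_p=A_p$ by (D). Let $\dot A_{\mathbb P}$ name the union of the sets $A_p$ for $p$ in the generic filter. Then $p\Vdash\dot A_{\mathbb P}\cap\gamma_p=A_p$.

**Theorem 3.2.** *Some condition of $\mathbb P$ forces $\neg\psi(\dot A_{\mathbb P})$.*

The proof ends in §6. **Assume for a contradiction that $\Vdash_{\mathbb P}\psi(\dot A_{\mathbb P})$.**

By Lemma 2.1, fix a name $\dot t$ for a $\psi$-chain of length $\omega_1$ that agrees with $\dot A_{\mathbb P}$ below $\omega_1$. Let $b(p)$ be the longest initial segment of $\dot t{\upharpoonright}\gamma_p$ decided by $p$. Since $\mathbb P$ adds no reals, we have:

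* **(b1)** $b(p)$ is a countable $\psi$-chain that agrees with $A_p$ below $\gamma_p$.
* **(b2)** If $p'\le p$, then $b(p')$ extends $b(p)$.
* **(b3)** Every $p$ has an extension $p'$ with $\mathrm{lh}(b(p'))\ge\gamma_p$.

## 4. Making progress at prescribed conditions

Fix $k:V\to V^*$ with critical point $\delta$ such that $k(\delta)>|V_{\delta+\omega+2}|$ and $V^*$ is closed under sequences of length $|V_{\delta+\omega+2}|$.

Call $M\in V$ a *reflection* if:

* $M\prec V_{\delta+\omega}$, $|M|<\delta$, and $\mathbb H,\mathbb B,E\in M$;
* $M\cap V_\delta=V_{\rho_M}$ for some Woodin cardinal $\rho_M$;
* every subset of $V_{\rho_M}$ has the form $D\cap V_{\rho_M}$ with $D\in M\cap V_{\delta+1}$.

For a reflection $M$ we have $\mathbb B\cap M=\mathbb B_{\rho_M}$. By the last clause and elementarity, a filter on this poset is $M$-generic for $\mathbb B$ exactly when it is $V$-generic for $\mathbb B_{\rho_M}$.

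Let $I$ be the set of reflections. Then $k[V_{\delta+\omega}]\in k(I)$, with associated Woodin cardinal $\delta$. If $a\subseteq\mathcal P_{\omega_1}(V_{\delta+\omega})$ is stationary, then $\{k[Y]:Y\in a\}$ is a subset of $k(a)$ that is stationary in $\mathcal P_{\omega_1}(k[V_{\delta+\omega}])$. Elementarity of $k$ therefore gives the following.

**Lemma 4.1.** *Suppose $a\subseteq\mathcal P_{\omega_1}(V_{\delta+\omega})$ is stationary, $S\subseteq V_{\delta+\omega}$ and $|S|<\delta$. Then there is a reflection $M\supseteq S$ such that $a\cap\mathcal P_{\omega_1}(M)$ is stationary in $\mathcal P_{\omega_1}(M)$.* ∎

Write $\mathbb Q$ for the tower $\mathbb Q_\delta$ **of $V$**. Let $K\subseteq\mathbb Q$ be $V$-generic, with embedding $j:V\to N$. Suppose $M$ is a reflection and $g\in V[K]$ is $V$-generic for $\mathbb B_{\rho_M}$.

By (T1), the sets $j[M]$ and $j[g]$ belong to $N$ and are countable there. So $p=(j[M],j[g])$ is a condition of $j(\mathbb P)$, with $\gamma_p=\rho_M$ and $A_p=E[g]\cap\rho_M$. Define
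$$t^K(M,g)=j(b)\big(j[M],j[g]\big).$$
This has two properties.

* **(S1)** In $V[K]$, $t^K(M,g)$ is a countable $\psi$-chain that agrees with $E[g]$ below $\rho_M$.
* **(S2)** If $(M',g')$ is another such pair, with $M\subseteq M'$ and $g\subseteq g'$, then $t^K(M',g')$ extends $t^K(M,g)$.

Property (S1) follows from (b1) once we know that $j(U)$ is the interpretation of $U$ in $V[K]$. This holds because $p[T_l]\subseteq p[j(T_l)]$ for $l=0,1$, and the latter two sets are disjoint.

For (S2), note that for $\alpha<\rho_M$ the elements of rank less than $j(\alpha)$ in either $j[M]$ or $j[M']$ are exactly those of $j[V_\alpha]$. So $(j[M'],j[g'])\le(j[M],j[g])$, and (b2) applies.

**Lemma 4.2 (Key lemma).** *Let $G\subseteq\mathbb B$ be $V$-generic. Let $\rho<\delta$ be Woodin in $V$, and let $K_0\in V[G]$ be $V$-generic for $\mathbb Q_\rho^V$. Let $S\in V$ be a subset of $V_{\delta+\omega}$ with $|S|^V<\delta$. Then there is a reflection $M\supseteq S$ with $\rho_M>\rho$ such that:*

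1. *$g=G\cap M$ is $V$-generic for $\mathbb B_{\rho_M}$;*
2. *some forcing extension of $V[g]$ contains a $V$-generic $K\subseteq\mathbb Q$ with*
$$K_0\subseteq K,\qquad g\in V[K],\qquad \mathrm{lh}(t^K(M,g))\ge\rho .$$

*Proof.* Work in $V$. Let $\tau$ be a $\mathbb B$-name for a subset of $\mathbb Q_\rho$, and let $q$ force that $\tau$ is a $V$-generic filter. By density, it suffices to find $q'\le q$ forcing the conclusion for $K_0=\tau$. Put
$$F=\{(r,c)\in\mathbb B\times\mathbb Q_\rho:r\Vdash c\in\tau\}.$$
By Lemma 2.2, there is $a_0\in\mathbb Q_\rho$ such that every $V$-generic filter containing $a_0$ is the value of $\tau$ under some $V$-generic filter containing $q$.

Let $a$ be the set of all $Y$ with $\rho\in Y$ for which there is $g$ such that
$$(Y,g)\in\mathbb P,\quad q\in g,\quad F[g]\cap Y=\mathrm{Fil}_\rho(Y),\quad \mathrm{lh}(b(Y,g))\ge\mathrm{otp}(Y\cap\rho).\tag{1}$$

*Claim. The set $a$ is stationary in $\mathcal P_{\omega_1}(V_{\delta+\omega})$.*

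Let $f:(V_{\delta+\omega})^{<\omega}\to V_{\delta+\omega}$. By (T2), choose a countable $\rho$-self-generic $Z\prec V_\chi$ with $a_0\in\mathrm{Fil}_\rho(Z)$ and $f,\delta,\rho,\mathbb B,E,F,\tau,q\in Z$.

The filter $\mathrm{Fil}_\rho(Z)$ is $Z$-generic and contains $a_0$. Apply the defining property of $a_0$ in the transitive collapse of $Z$. This gives a $Z$-generic $g_0\subseteq\mathbb B$ with
$$q\in g_0,\qquad F[g_0]\cap Z=\mathrm{Fil}_\rho(Z).$$
So $p=(Z\cap V_{\delta+\omega},g_0)\in\mathbb P$. By (b3), choose $(Y,g)\le p$ with $\mathrm{lh}(b(Y,g))\ge\gamma_p$.

We have $Y\cap V_\rho=Z\cap V_\rho$. Hence $\mathrm{Fil}_\rho(Y)=\mathrm{Fil}_\rho(Z)$ and $\mathrm{otp}(Y\cap\rho)<\gamma_p$. Since $F[g]\subseteq V_\rho$, (D) also gives $F[g]\cap Y=F[g_0]\cap Z$. Thus (1) holds, and $Y\in a$. By Lemma 3.1, $Y$ is closed under $f$. This proves the claim.

By Lemma 4.1, choose a reflection $M\supseteq S\cup\{q,F,\rho\}$ such that $a\cap\mathcal P_{\omega_1}(M)$ is stationary in $\mathcal P_{\omega_1}(M)$. Copy this set along a bijection between $M$ and $|M|$ to obtain a condition $a'\in\mathbb Q$.

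Let $K\ni a'$ be $V$-generic, with embedding $j:V\to N$. By (T1), $j[M]\in j(a)$. A witness to this in $N$ is a subset of $j[\mathbb B\cap M]$. So it has the form $j[g]$, where $g\in V[K]$ is $M$-generic. By (T1) again, computing in $N$,
$$\mathrm{Fil}_{j(\rho)}(j[M])=\{j(c):c\in\mathbb Q_\rho,\ j[\textstyle\bigcup c]\in j(c)\}=j[K\cap\mathbb Q_\rho].$$
Also $j(F)[j[g]]\cap j[M]=j[F[g]]$ and $\mathrm{otp}(j[M]\cap j(\rho))=\rho$. So (1), applied in $N$, says that
$$g\text{ is }V\text{-generic for }\mathbb B_{\rho_M},\quad q\in g,\quad F[g]=K\cap\mathbb Q_\rho,\quad \mathrm{lh}(t^K(M,g))\ge\rho.\tag{2}$$

Fix a $\mathbb Q$-name $\dot g$ such that $a'$ forces (2). Apply Lemma 2.2 to $a'$ and $\dot g$, obtaining $q_1\le q$ in $\mathbb B_{\rho_M}$. By (T3), choose $q'\le q_1$ in $\mathbb B$ forcing that $\dot G\cap M$ is $V$-generic for $\mathbb B_{\rho_M}$.

Now let $G\ni q'$ be $V$-generic, and put $g=G\cap M$. Since $q_1\in g$, some forcing extension of $V[g]$ contains a $V$-generic $K\ni a'$ with $\dot g^K=g$. Then $g\in V[K]$ and (2) holds. Finally, $\mathbb Q_\rho\subseteq M$, so (D) gives
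$$\tau^G=F[G]=F[g]\subseteq K.\qquad∎$$

## 5. End-extensions in $V^{\mathbb H}$

Let $H\subseteq\mathbb H$ be $V$-generic, and put $W=V[H]$ and $A=\dot A^H$. We work in $W$ in this section and the next. Self-genericity and $\mathrm{Fil}_\delta$ now refer to the tower $\mathbb Q_\delta^W$. Reflections are still those of $V$.

Since $\mathbb H\in V_\delta$, the embedding $k$ lifts to $k:W\to V^*[H]$, with the same closure property. It defines an ultrafilter
$$\mathcal U=\{B\subseteq I:k[V_{\delta+\omega}]\in k(B)\},$$
which is $\delta$-complete in $W$.

Let $\mathfrak W$ be the structure $(W_\chi,\in,V_\chi)$ with constants for $\delta,\mathbb H,H,\dot A,\mathbb B,E,b,T_0,T_1,\mathcal U$. A *model* is a countable $X\prec\mathfrak W$. Lemma 3.1 holds for $\mathfrak W$ and $W_{\delta+\omega}$, with the same proof.

For a model $X$ with transitive collapse map $c_X$, put
$$\delta_X=c_X(\delta),\qquad V^X=c_X[X\cap V_\chi].$$
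Thus $c_X[X]=V^X[c_X(H)]$. If $X$ is $\delta$-self-generic, then
$$G_X=c_X\big[\{(h,\dot a)\in\mathbb B\cap X:h\in H,\ \dot a^H\in\mathrm{Fil}_\delta(X)\}\big]$$
is $V^X$-generic for $c_X(\mathbb B)$. If $X\sqsubseteq X'$, the two collapse maps agree on $X\cap W_\delta$, and $\mathrm{Fil}_\delta(X)\subseteq\mathrm{Fil}_\delta(X')$. So $G_X\subseteq G_{X'}$ when both models are $\delta$-self-generic.

**Lemma 5.1.** *If $X$ is a $\delta$-self-generic model, then $c_X(E)[G_X]=A\cap\delta_X$.*

*Proof.* Let $\alpha\in X\cap\delta$. Split $\mathcal P_{\omega_1}(\alpha\cup\omega_1)$ into two pieces according to whether $\mathrm{otp}(Z\cap\alpha)\in A$. The piece containing $X\cap(\alpha\cup\omega_1)$ belongs to $\mathrm{Fil}_\delta(X)$. By (T1), it forces $\alpha\in\dot A^*$ if $\mathrm{otp}(X\cap\alpha)\in A$, and it forces $\alpha\notin\dot A^*$ otherwise. Since $c_X(\alpha)=\mathrm{otp}(X\cap\alpha)$, the lemma follows. ∎

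**Lemma 5.2.** *Let $X$ be a model and let $x$ be hereditarily countable. There is a $\delta$-self-generic model $X'\sqsupseteq X$ such that:*

1. *$x\in V^{X'}[G_{X'}]$;*
2. *$V^{X'}$ and $V^X$ have the same sets of rank at most $\delta_X$;*
3. *there is a reflection $S\in X'$ such that $c_{X'}(\rho_S)=\delta_X$ and $M\subseteq S$ for every reflection $M\in X$.*

*Proof.* We end-extend $X$ in three steps.

**Step 1: adding a reflection.** Choose $S\in\bigcap(\mathcal U\cap X)$ and put $\rho=\rho_S$. We may take $\rho$ arbitrarily large below $\delta$. Then $X\cap W_\delta\subseteq W_\rho$, and $S$ includes every reflection in $X$. The set
$$X^+=\{f(S):f\in X,\ \mathrm{dom}(f)=I\}$$
is a model that includes $X\cup\{S\}$.

Suppose $f\in X$ and $f(S)\subseteq W_\rho$. Then $f(M)\subseteq W_{\rho_M}$ for $\mathcal U$-almost all $M$. So $D=k(f)(k[V_{\delta+\omega}])$ is a subset of $W_\delta$, and $f(M)=D\cap W_{\rho_M}$ for almost all $M$. This last property defines $D$ from $f$ and $\mathcal U$. Hence $D\in X$ and $f(S)=D\cap W_\rho$.

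In the same way, if $f(S)\in V$ then $D\in V$. If $f(S)\in W_\rho$, then $D\in W_\delta$ and $f(S)=D$. Therefore
$$X^+\cap W_\rho=X\cap W_\delta,\qquad X^+\cap V_{\rho+1}=\{D\cap V_\rho:D\in X\cap V_{\delta+1}\}.$$
So $X\sqsubseteq X^+$, and every model $X'\sqsupseteq X^+$ satisfies clauses 2 and 3.

**Step 2: coding $x$.** Let $y\subseteq\omega$ code $x$. Fix in $X$ a partition $\langle C_z:z\subseteq\omega\rangle$ of $\{\gamma<\delta:\mathrm{cf}(\gamma)=\omega\}$ into stationary sets. Choose an elementary submodel $R$ of a much larger rank initial segment such that $\mathfrak W,X^+\in R$ and $R\cap\delta=\gamma\in C_y$.

Starting from $X^+$, repeat Step 1 $\omega$ times. Perform each step inside $R$, and choose the new ordinals $\rho$ to be cofinal in $\gamma$. Each model obtained is a subset of $R$. Their union is a model $X_1\sqsupseteq X^+$ with $\sup(X_1\cap\delta)=\gamma$.

One more use of Step 1 gives $X_2\sqsupseteq X_1$ and $\rho'\in X_2\cap\delta$ with $X_2\cap\rho'=X_1\cap\delta$. For $m<\omega$, put
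$$a_m=\{Z\in\mathcal P_{\omega_1}(\rho'):\sup Z\in C_z\text{ for some }z\ni m\}.$$
The set $C_\omega\in X_1$ is unbounded in $\rho_M$ for almost all $M$, hence in $\rho'$. So $\bigcup a_m=\rho'$.

The sequence $\langle a_m:m<\omega\rangle$ belongs to $X_2$. For every model $X'\sqsupseteq X_2$,
$$m\in y\iff X'\cap\rho'\in a_m\iff a_m\in\mathrm{Fil}_\delta(X').$$
Thus every $\delta$-self-generic model $X'\sqsupseteq X_2$ satisfies clause 1.

**Step 3: capturing dense sets.** Capturing is preserved under $\sqsubseteq$. By a bookkeeping construction of length $\omega$, it now suffices to prove the following: if $Z$ is a model and $D\in Z$ is dense in $\mathbb Q_\delta^W$, then some model $Z'\sqsupseteq Z$ captures $D$.

Let $a$ be the set of countable $Y\prec W_{\delta+\omega}$ such that no countable $Y'\prec W_{\delta+\omega}$ with $Y\sqsubseteq Y'$ captures $D$. Suppose $a$ is stationary in $\mathcal P_{\omega_1}(W_{\delta+\omega})$. Then $a\in k(\mathbb Q_\delta^W)$, so there is $d\in k(D)$ with $d\le a$.

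In $V^*[H]$, choose a countable $Y'\prec k(W_{\delta+\omega})$ that is closed under $k{\upharpoonright}W_{\delta+\omega}$, contains $d$, and satisfies $Y'\cap\bigcup d\in d$. Then $Y=Y'\cap W_{\delta+\omega}$ belongs to $a$, and $k(Y)=k[Y]\subseteq Y'$.

Moreover $k(Y)\cap k(\delta)=Y\cap\delta$. For $\alpha$ in this set,
$$Y'\cap W_\alpha=Y\cap W_\alpha=k(Y)\cap W_\alpha .$$
So in $V^*[H]$, the set $Y'$ end-extends $k(Y)$ below $k(\delta)$ and captures $k(D)$. This contradicts $k(Y)\in k(a)$.

Hence $a$ is nonstationary. Since $a\in Z$, we have $Z\cap W_{\delta+\omega}\notin a$. Take a countable $Y'\prec W_{\delta+\omega}$ that captures $D$, with $Z\cap W_{\delta+\omega}\sqsubseteq Y'$. By Lemma 3.1, $Z'=Z(Y')$ is as required. ∎

## 6. Proof of Theorem 3.2

Still in $W$, we build a $\psi$-chain of length $\omega_1$ that agrees with $A$.

By recursion on $\xi<\omega_1$ we choose $\delta$-self-generic models $X_\xi$, filters $K_\xi$ and reflections $M_\xi$. Write $c_\xi,\delta_\xi,V^\xi,G_\xi$ for the objects associated with $X_\xi$. We require the following.

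* **(i)** The models $X_\xi$ are $\sqsubseteq$-increasing, and the ordinals $\delta_\xi$ are strictly increasing.
* **(ii)** $K_\xi$ is $V^\xi$-generic for $c_\xi(\mathbb Q)$, and these filters are $\subseteq$-increasing.
* **(iii)** $M_\xi\in X_{\xi+1}$, the reflections $M_\xi$ are $\subseteq$-increasing, and $c_{\xi+1}(\rho_{M_\xi})>\delta_\xi$.
* **(iv)** The filter $g_\xi=G_{\xi+1}\cap c_{\xi+1}(M_\xi)$ is $V^{\xi+1}$-generic for $c_{\xi+1}(\mathbb B\cap M_\xi)$ and belongs to $V^{\xi+1}[K_{\xi+1}]$. The chain
$$t_\xi=t^{K_{\xi+1}}\big(c_{\xi+1}(M_\xi),g_\xi\big),$$
computed in that model from $c_{\xi+1}(b)$, has length at least $\delta_\xi$.

**The first stage.** Take any $\delta$-self-generic model $X_0$, using Lemma 5.2, and any $V^0$-generic $K_0$.

**Limit stages.** Take the unions of the models and of the filters. The union of the models is $\delta$-self-generic. Every dense subset of $c_\xi(\mathbb Q)$ in $V^\xi$ has the form $c_\xi(D)$, where $D\in X_\zeta$ for some $\zeta<\xi$. It includes $c_\zeta(D)$, which meets $K_\zeta$. So $K_\xi$ is $V^\xi$-generic.

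**Successor stages.** Apply Lemma 5.2 to $X_\xi$ and $x=K_\xi$, obtaining $X_{\xi+1}$ and $S$.

By clause 3 of that lemma, $\delta_\xi<\delta_{\xi+1}$, the ordinal $\delta_\xi$ is Woodin in $V^{\xi+1}$, and $M_\zeta\subseteq S$ for all $\zeta<\xi$. By clause 2, $K_\xi$ is $V^{\xi+1}$-generic for that model's $\mathbb Q_{\delta_\xi}$. By clause 1, $K_\xi\in V^{\xi+1}[G_{\xi+1}]$.

Lemma 4.2, read as a statement about the forcing relation, holds in $V^{\xi+1}$ by elementarity. Apply it there to $G_{\xi+1}$, $\delta_\xi$, $K_\xi$ and $c_{\xi+1}(S)$. It yields a reflection of $V^{\xi+1}$, which we write as $c_{\xi+1}(M_\xi)$, and a filter $K_{\xi+1}$. Since $V^{\xi+1}[g_\xi]$ is countable, $K_{\xi+1}$ can be found in $W$. Requirements (i)–(iv) hold, and the recursion is complete.

**Each $t_\xi$ is a $\psi$-chain in $W$ that agrees with $A$ below $\delta_\xi$.** In $V^{\xi+1}[K_{\xi+1}]$, the trees $c_{\xi+1}(T_0)$ and $c_{\xi+1}(T_1)$ project to complements. Their projections are contained in those of $T_0$ and $T_1$ respectively. So this model interprets $U$ correctly.

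By (S1), $t_\xi$ is therefore a $\psi$-chain in $W$, and it agrees with $c_{\xi+1}(E)[g_\xi]$ below $\delta_\xi$. By (D) and Lemma 5.1, that set coincides with $A$ below $\delta_\xi$.

**If $\zeta<\xi$, then $t_\xi$ extends $t_\zeta$.** The elementary embedding
$$\pi=c_{\xi+1}\circ c_{\zeta+1}^{-1}:V^{\zeta+1}\to V^{\xi+1}$$
fixes all sets of rank less than $\delta_{\zeta+1}$. Hence $\pi[K_{\zeta+1}]=K_{\zeta+1}\subseteq K_{\xi+1}$. So $\pi$ lifts to an elementary embedding
$$V^{\zeta+1}[K_{\zeta+1}]\to V^{\xi+1}[K_{\xi+1}]$$
that sends $K_{\zeta+1}$ to $K_{\xi+1}$. The lift fixes $g_\zeta$ and $t_\zeta$, because they are hereditarily countable in its domain. Thus in $V^{\xi+1}[K_{\xi+1}]$,
$$t_\zeta=t^{K_{\xi+1}}\big(c_{\xi+1}(M_\zeta),g_\zeta\big).$$

We have $M_\zeta\subseteq M_\xi$. The elements of $g_\zeta$ belong to $G_{\xi+1}$ and have rank less than $\delta_{\zeta+1}\le\delta_\xi$, so $g_\zeta\subseteq g_\xi$ by (iii). Now (S2) shows that $t_\xi$ extends $t_\zeta$.

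The ordinals $\delta_\xi$ are cofinal in $\omega_1$. So the union of the $t_\xi$ is a $\psi$-chain of length $\omega_1$ that agrees with $A$ below $\omega_1$. By Lemma 2.1, $\psi(A)$ holds in $W$. This contradicts the choice of $\dot A$ and proves Theorem 3.2. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Clearly (2) and (3) each imply (1).

We first note that if a poset $\mathbb S$ forces $\varphi$, then some poset in $V_\delta$ does, and that poset can be taken $\sigma$-closed if $\mathbb S$ is. Fix trees $T_0,T_1$ as in §3. Take a supercompactness embedding $k:V\to V^*$ with $\mathbb S\in V^*_{k(\delta)}$, and with enough closure that the extensions of $V$ and $V^*$ by $\mathbb S$ have the same $H(\omega_2)$.

In those extensions $k(T_0)$ and $k(T_1)$ project to complements. Since they project to $U$ and its complement in $V$, they compute the canonical interpretation of $U$. So $V^*$ has a poset of the required kind of rank less than $k(\delta)$, and elementarity gives one in $V_\delta$.

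Now suppose (1) holds. Write $\varphi$ as $\exists A\subseteq\omega_1\,\neg\psi(A)$, and choose $\mathbb H\in V_\delta$ forcing it. By Theorem 3.2, some $\sigma$-closed poset forces $\varphi$. Reflecting again gives a $\sigma$-closed $\mathbb P_\varphi\in V_\delta$ that forces $\varphi$.

There are only countably many sentences. So we can choose $\lambda_0<\delta$ above $2^{\aleph_0}$ and above the sizes of all these posets.

For $\lambda\ge\lambda_0$, the standard absorption theorem says that $\mathrm{Col}(\omega_1,\lambda)$ is forcing equivalent to $\mathbb P_\varphi\times\mathrm{Col}(\omega_1,\lambda)$. The second factor remains $\sigma$-closed after forcing with the first. So (2) follows from Lemma 2.1(b). The same lemma gives (3), since $V^{\mathrm{Col}(\omega_1,<\delta)}$ is a $\sigma$-closed extension of $V^{\mathrm{Col}(\omega_1,\lambda_0)}$. ∎

**Proof of Corollary B.** Let $V'$ be a forcing extension satisfying $\diamondsuit_G^\infty$. It satisfies CH and has a supercompact cardinal. By Theorem A in $V'$, a $\Sigma_2$ sentence about $(H(\omega_2),\in)$ holds in $V'$ exactly when it is forceable over $V'$.

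By Woodin's theorem on the invariance of $\Omega$-satisfiability [BCL], if there is a proper class of Woodin cardinals, then the same sentences about $H(\omega_2)$ are forceable over $V$ and over any forcing extension of $V$. So the theory does not depend on $V'$. Finally, by Lemma 2.1(b), a forceable $\Sigma_2$ sentence is forceable together with CH. ∎

**Proof of Corollary C.** In $W$, the transitive collapse of an elementary submodel of $W_\alpha$ that has size $\aleph_1$ and includes $\omega_1$ is a model $N$ of the required kind. Using a universal $\Sigma_1$ formula, the assertion $H(\omega_2)^N\prec_{\Sigma_1}H(\omega_2)$ is $\Pi_1$ in $N$. So the existence of such an $N$ is a $\Sigma_2$ statement about a real $r$ coding $\Theta$. Apply Theorem A with $U=\{r\}$. ∎

**Proof of Corollary D.** Let $\varphi$ be forceable. By Theorem A, there are a collapse $\mathbb C=\mathrm{Col}(\omega_1,\lambda)$ and a $\mathbb C$-name $\dot A$ for a subset of $\omega_1$ witnessing $\varphi$. Let $\theta$ be the size of the transitive closure of $\{\mathbb C,\dot A\}$.

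By hypothesis, some $\sigma$-closed extension $V[K]$ has an elementary embedding $j:V\to N$ with critical point $\omega_2^V$, $j(\omega_2^V)>\theta$ and $j[\theta]\in N$. Then $\mathbb C,\dot A\in N$. In $N$, CH holds and $\mathbb C$ is an atomless $\sigma$-closed poset of size $\aleph_1$. So $\mathbb C$ is equivalent there to $\mathrm{Col}(\omega_1,\mathbb R)$.

Let $g\subseteq\mathbb C$ be $V[K]$-generic. The model $V[K][g]$ is a $\sigma$-closed extension of $V[g]$. By Lemma 2.1(b), $\dot A^g$ is still a witness there. By downward absoluteness of $\Pi_1$ formulas, it is a witness in $N[g]$. By homogeneity, $\mathrm{Col}(\omega_1,\mathbb R)$ forces $\varphi$ over $N$. By elementarity of $j$, it does so over $V$. ∎

## References

[ALM] D. Asperó, P. Larson and J. T. Moore, *Forcing axioms and the continuum hypothesis*, Acta Math. 210 (2013), 1–29.

[AS] D. Asperó and R. Schindler, *Martin's Maximum$^{++}$ implies Woodin's axiom $(\ast)$*, Ann. of Math. 193 (2021), 793–835.

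[BCL] J. Bagaria, N. Castells and P. Larson, *An $\Omega$-logic primer*, in Set Theory, Trends in Mathematics, Birkhäuser, 2006, 1–28.

[FKLM] I. Farah, R. Ketchersid, P. Larson and M. Magidor, *Absoluteness for universally Baire sets and the uncountable II*, in Computational Prospects of Infinity, Part II, World Scientific, 2008, 163–192.

[FMS] M. Foreman, M. Magidor and S. Shelah, *Martin's Maximum, saturated ideals, and non-regular ultrafilters. Part I*, Ann. of Math. 127 (1988), 1–47.

[K] B. König, *Generic compactness reformulated*, Arch. Math. Logic 43 (2004), 311–326.

[KLZ] R. Ketchersid, P. Larson and J. Zapletal, *Regular embeddings of the stationary tower and Woodin's $\Sigma^2_2$ maximality theorem*, J. Symbolic Logic 75 (2010), 711–727.

[KW] P. Koellner and W. H. Woodin, *Incompatible $\Omega$-complete theories*, J. Symbolic Logic 74 (2009), 1155–1170.

[L] P. Larson, *The Stationary Tower: Notes on a Course by W. Hugh Woodin*, University Lecture Series 32, Amer. Math. Soc., 2004.

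[LS] P. Larson and S. Shelah, *The stationary set splitting game*, Math. Log. Quart. 54 (2008), 187–193.

[S] H. Sakai, *An extension of Subcomplete Forcing Axiom which implies $\diamondsuit^+$*, arXiv:2609.16881.

[W1] W. H. Woodin, *The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal*, de Gruyter, 1999.

[W2] W. H. Woodin, *Beyond $\Sigma^2_1$ absoluteness*, Proc. ICM (Beijing, 2002), Vol. I, 515–524; arXiv:math/0212406.
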